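\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\hh}{\hat{h}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\td}{\operatorname{trdeg}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\ord}{\operatorname{ord}}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Geometric Bogomolov conjecture and unlikely intersections]
{Geometric Bogomolov conjecture and unlikely intersections for abelian varieties in positive characteristic}
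\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a common generalization of the geometric Bogomolov conjecture and the Zilber--Pink conjecture for abelian varieties with trivial trace over function fields of positive characteristic. If a subvariety $X$ lies in no proper torsion coset, then the points of $X$ at small canonical distance from a subgroup of codimension greater than $\dim X$ are not Zariski dense. We make no assumption on the reduction, on the projections of $X$, or on the heights and fields of definition of the points. For an arbitrary abelian variety we prove the corresponding statement under a height bound on the factors that come from finite fields.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection{Motivation and statements}

Let $K$ be a function field over an algebraically closed field $k$, and let $A$ be an abelian variety over $\Kb$. Let $\hh$ be the canonical height of an even ample line bundle, and put
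\[
A(\epsilon):=\{x\in A(\Kb)\mid \hh(x)\le\epsilon\}.
\]
An irreducible closed subvariety $X\subset A$ is \emph{special} if it is the sum of an abelian subvariety, a torsion point, and the image of a $k$-subvariety of the $\Kb/k$-trace of $A$.

Yamaki conjectured in \cite{Y1} that only special subvarieties have dense small points. Extending Gubler's theorem \cite{Gu1}, he proved that small points are not dense when the quotient of $X$ by its stabilizer has larger dimension than its abelian part at some place. The conjecture was later proved in characteristic zero \cite{GH,CGHX}, and then in general with the help of Yamaki's reduction \cite{Y2}.

\begin{Theorem}[Xie--Yuan \cite{XY}]\label{XY}
If $X$ is not special, then $X\cap A(\epsilon)$ is not Zariski dense in $X$ for some $\epsilon>0$.
\end{Theorem}

Lin, Lu and Yap \cite{LLY} have given a uniform version. In characteristic zero, Liu \cite{Liu} has replaced $A(\epsilon)$ by $\Gamma+A(\epsilon)$ with $\Gamma$ of finite rank.

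Theorem~\ref{XY} concerns points near the zero subgroup. We consider points near all subgroups of large codimension at once. Let $A^{[r]}$ be the union of the abelian subvarieties of codimension at least $r$. The Zilber--Pink conjecture, in Pink's form \cite{Pink}, predicts that $X\cap(A^{[\dim X+1]}+A_{\mathrm{tors}})$ is not dense unless $X$ lies in a proper torsion coset. Over $\overline{\mathbb Q}$ this is due to Habegger and Pila \cite{HP} for curves, and the general case is the subject of the preprint \cite{OAI}. Barroero and Dill \cite{BD} reduced all fields of characteristic zero to $\overline{\mathbb Q}$. For versions with small points over $\overline{\mathbb Q}$, see Viada \cite{Vi}. These works use Ax's theorem, o-minimality or the product theorem in characteristic zero, and we know of no counterpart in the literature in positive characteristic.

Let $s(X)$ be the largest codimension of a special subvariety of $A$ containing $X$. Let $A^{\mathrm f}$ be the largest quotient of $A$ by an abelian subvariety that is isogenous to an abelian variety defined over a finite field. We write $x^{\mathrm f}$ for the image of $x$ in $A^{\mathrm f}$, and fix a canonical height on $A^{\mathrm f}$ as well.

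\begin{Theorem}\label{main}
Suppose that $k$ has positive characteristic. Let $X\subset A$ be an irreducible closed subvariety, and let $r>\dim X+s(X)$. For every $R>0$ there is an $\epsilon>0$ such that
\[
\{x\in X(\Kb)\cap(A^{[r]}+A(\epsilon))\mid \hh(x^{\mathrm f})\le R\}
\]
is not Zariski dense in $X$.
\end{Theorem}

The case $r=\dim A$ is Theorem~\ref{XY} in positive characteristic. The condition involving $R$ is empty if $A^{\mathrm f}=0$, for example if the trace is trivial.

\begin{Corollary}\label{cor}
Suppose that $k$ has positive characteristic and that $A$ has trivial $\Kb/k$-trace. Put $d=\dim X$.
\begin{enumerate}
\item If $X$ lies in no proper torsion coset, then $X\cap(A^{[d+1]}+A(\epsilon))$ is not dense in $X$ for some $\epsilon>0$.
\item If $X$ lies in no proper coset and $\Gamma\subset A(\Kb)$ is a subgroup with $\dim_{\mathbb Q}\Gamma\otimes\mathbb Q<\infty$, then $X\cap(A^{[d+1]}+\Gamma+A(\epsilon))$ is not dense in $X$ for some $\epsilon>0$.
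\end{enumerate}
\end{Corollary}

One cannot replace $d+1$ by $d$, as any $X$ dominating a $d$-dimensional quotient of $A$ shows. In (2), division by the characteristic is allowed in $\Gamma$, unlike in Hrushovski's Mordell--Lang theorem \cite{Hr}.

\subsection{Ideas}

A generic family of counterexample points can have coordinates whose heights grow at different rates. Following \cite{OAI}, we separate these scales and keep the slower coordinates as parameters. The argument of \cite{OAI} then uses the product theorem, which fails in characteristic $p$. We instead bring all coordinates to one scale by powers of Frobenius. The subgroups give a nef class $L$ on the resulting product, and our point $y$ has negligible $L$-height.

Let $W$ be the smallest subvariety of bounded degree through $y$. Unless an abelian subvariety obstructs it, we find local equations for an \'etale cover of $W$ whose heights are bounded \emph{independently of $W$}. We apply this to every $[p^m]W$. Multiplication by $p$ raises $v$-adic distances to at least the $p$-th power, so the bounded error becomes negligible. It follows that $W-y$ has negligible height. If $W$ is a point, it also follows that $K(y)$ has negligible discriminant.

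We finish with the Bogomolov theorem over globally valued fields \cite{LLY} and with Hrushovski's theorem. These two results and Theorem~\ref{XY} are inputs to the proof. As in \cite{LLY}, we express uniformity through ultrapowers.

\subsection{Further questions}

The natural full statement is Theorem~\ref{main} without the bound $R$. We do not prove it. Frobenius identifies different scales of a factor defined over a finite field, and Lemma~\ref{product}(1) then fails. Our $\epsilon$ is not effective, and the method says nothing in characteristic zero.

\subsection{Organization}

In \S1 we introduce twisted products and their nef classes. We construct equations in \S2 and bound their heights in \S3. Points of small discriminant are studied in \S4. The main results are proved in \S5.

\subsection{Conventions and terminology}

From now on $k$ has characteristic $p>0$, and $\ell\ne p$ is a fixed prime. Heights are defined by a normal projective model of $K$ with an ample line bundle, as in \cite{Y1}. Until \S\ref{proofmain}, this model is a smooth curve $S$ of genus $g_S$.

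We put $|a|_v=e^{-\ord_va}$ and write $h$ for the Weil height. A sum $\sum_w$ runs over the places of a sufficiently large finite extension $K'$, with weights $[K'_w:K_v]/[K':K]$. Heights of subvarieties $V$ are normalized by $(\dim V+1)\deg V$. Even line bundles carry their canonical metrics, and $\|f\|_w$ is the supremum norm of a section $f$. The quotient by an abelian subvariety $B$ is denoted by $\pi_B$. The \emph{locus} of a point over a field is the smallest closed subset defined over that field that contains it.

\section{Frobenius twists of abelian varieties}

\subsection{Ultrapowers}

Fix a countably incomplete ultrafilter on a set $I$. An \emph{internal} object is a family of objects indexed by $I$, taken up to agreement on a member of the ultrafilter. Constructions with internal objects are performed index by index. An object independent of the index is called \emph{fixed}.

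For internal real numbers, $a=O(b)$ means that $|a|\le Cb$ for some fixed $C$, and $a=o(b)$ means that this holds for every fixed $C>0$. A number is \emph{bounded} if it is $O(1)$ and \emph{infinitesimal} if it is $o(1)$.

Let $\bK$ and $\Omega$ be the ultrapowers of $K$ and $\Kb$. The algebraic closure $\Omega_0$ of $\bK$ in $\Omega$ consists of the elements of bounded degree over $K$. A subvariety of $\mathbb P^n_\Omega$ is the same thing as an internal subvariety of bounded degree. By means of Chow forms, an internal reduced closed $K$-subscheme of bounded degree defines a closed subset of $\mathbb P^n_\bK$. \emph{Subvarieties and morphisms are understood in the ordinary sense over $\Omega$ or its subfields, unless they are called internal.}

If $q$ is an internal element of $p^{\mathbb Z}$, then $a\mapsto a^q$ is an automorphism of $\Omega$ that multiplies heights by $q$. We write $A^{(q)}$ and $x^{(q)}$ for conjugates under it. When $q$ is unbounded, the Frobenius isogeny $A\to A^{(q)}$ is internal but is not a morphism over $\Omega$.

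\subsection{Twisted products}\label{twisted}

Let $A_0,\dots,A_m$ be abelian varieties over $\Kb$, possibly zero, with $A_j^{\mathrm f}=0$ for $j\ge1$. Let $1=s_0,s_1,\dots,s_m$ be internal powers of $p$ with $s_j=o(s_{j+1})$. After isogenies and a finite extension of $K$, we may assume the following.
\begin{itemize}
\item $A_j=A_j'\times A_j''$, where $A'_j$ has trivial trace and $A_j''$ is defined over $k$.
\item Each factor has an even very ample line bundle of Euler characteristic prime to $p$, defined over $k$ in the case of $A''_j$.
\item These data and all homomorphisms between the factors are defined over $K$, and the reduction is semi-abelian everywhere.
\end{itemize}
Let $\tau$ be the largest $j$ with $A'_j\neq0$, and put $\tau=0$ if there is none. Set
\[
q=s_\tau,\qquad q_j=q/s_j,\qquad \bA_j=A_j^{(q_j)},\qquad \bA=\prod_j\bA_j .
\]
We call $\bA$ a \emph{twisted product}. It is defined over $\bK$, as is the product line bundle $H$. Write $\bA=\bA_0'\times\bT$, where $\bA'_0=(A_0')^{(q)}$. Semi-abelian models and canonical metrics commute with base change, and $q_j\le q$. Hence:
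\begin{itemize}
\item[(P1)] $\bA$ has semi-abelian reduction, which is good outside a fixed finite set $D$.
\item[(P2)] Its Lie algebra has a $K$-basis whose maximum norms agree with the norms of the N\'eron model up to factors $e^{\pm c_v}$ with $\sum_vc_v=O(q)$.
\item[(P3)] $H$ has a section $s$ over $K$ with $s(0)\neq0$ and $\sum_v\log\|s\|_v=O(q)$.
\item[(P4)] Canonical and naive heights of subvarieties differ by $O(q)$, uniformly. On $\bT$ they differ by $o(q)$.
\end{itemize}
We use the algebraically closed fields
\[
F=\{a\in\Omega\mid h(a)=O(q)\},\qquad \kappa=\{a\in\Omega\mid h(a)=o(q)\},
\]
and $K_0=\{a^q\mid a\in\Kb\}\subset F\cap\Omega_0$. The factor $\bT$ is defined over $\kappa\cap\bK$. A point $y$ is \emph{small} if $\hh_H(y)=o(q)$. By (P4), the small points of $\bT$ are its $\kappa$-points.

We recall a descent principle, which follows by specializing an isogeny (cf.\ \cite[\S3.1]{XY}).
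\begin{itemize}
\item[(D)] Let $E_1,E_2$ be algebraically closed fields, algebraically independent over an algebraically closed subfield $E$. An abelian variety isogenous both to one over $E_1$ and to one over $E_2$ is isogenous to one over $E$.
\end{itemize}

\begin{Lemma}\label{product}
\begin{enumerate}
\item Every abelian subvariety of $\bA$ has the form $\prod_jB_j^{(q_j)}$ with fixed $B_j\subset A_j$.
\item The $F/\kappa$-trace of $\bA'_0$ is trivial.
\end{enumerate}
\end{Lemma}

\begin{proof}
The $A_j$ are defined over a finitely generated field. Let $t$ be a transcendence basis of this field over $\mathbb F_p$. A nonzero polynomial $G$ satisfies $G(t,t^Q)\ne0$ once $Q>\deg G$. So $t^{q_i}$ and $t^{q_j}$ are algebraically independent for $i\ne j$. By (D) and the assumption on $A_j^{\mathrm f}$, we have $\operatorname{Hom}(\bA_i,\bA_j)=0$. Now (1) follows from Chow's theorem on the descent of abelian subvarieties.

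The field $K_0$ has transcendence degree one over the image of $k$, which lies in $\kappa$, and $K_0\not\subset\kappa$. Thus (D) also gives (2).
\end{proof}

\subsection{Nef classes}\label{nef}

In this subsection and in \S2, $\bA$ may be any abelian variety over $\bK$ whose internal endomorphisms are all defined over $K$. We put $g=\dim\bA$ and let $H$ be even and very ample.

A \emph{bounded nef class} is an internal nef real divisor class $L$ with $L\le CH$ for a fixed $C$. Equivalently, $L=\phi^*H$ for an internal $\phi\in\End(\bA)\otimes\mathbb R$ of bounded Rosati norm. For an irreducible closed subset $Z$, put
\[
\nu(Z)=\nu_L(Z):=\max\{i\mid L^iH^{\dim Z-i}\cdot Z\text{ is not infinitesimal}\}.
\]
This is the order of growth of $\deg_{\lambda L+H}Z$ as the fixed number $\lambda$ tends to infinity. It does not depend on $H$. It is monotone in $Z$, since a subvariety of $Z$ is a component of a proper intersection of $Z$ with hypersurfaces of bounded degree.

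On a twisted product, a point $y\in\bA(F)$ is called \emph{$L$-small} if $\hh_L(y)=o(q)$. An infinitesimal change of $\phi$ affects neither this notion nor $\nu$.

\begin{Lemma}\label{quotient}
Let $B\subset\bA$ be an abelian subvariety. There is a bounded nef class $L_1$ on $\bA/B$ such that $\pi_B^*L_1\le L+o(1)H$ and
\[
\nu_L(Z)=\nu_L(B)+\nu_{L_1}(\pi_BZ)
\]
for every $B$-stable $Z$.
\end{Lemma}

\begin{proof}
Let $e$ be the Rosati-symmetric idempotent with image $B$. Let $\Pi$ be the spectral projector of $\phi e\phi^\dagger$ for its non-infinitesimal eigenvalues, and put $L'=(\Pi\phi)^*H$. Then $(1-\Pi)\phi e$ is infinitesimal. So $L$ is infinitesimally close to $L'+\pi_B^*L_1$, where $L_1$ is defined by
\[
\pi_B^*L_1=((1-\Pi)\phi(1-e))^*H .
\]
We have $\deg_{\lambda L+H}B=\deg_HB\prod_i(1+\lambda a_i)$, where the $a_i$ are the eigenvalues of $L|_B$ relative to $H|_B$. Hence $\Pi$ has rank $\nu_L(B)$, and $(L')^{\nu_L(B)+1}$ has degree zero on every subvariety. Expanding the powers of $L'+\pi_B^*L_1$ gives the inequality $\le$.

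For the reverse inequality, use
\begin{multline*}
L^iH^{\dim B-i}\cdot\pi_B^*(L_1^jH_1^{\dim\pi_BZ-j})\cdot Z\\
=(L^iH^{\dim B-i}\cdot B)\,(L_1^jH_1^{\dim\pi_BZ-j}\cdot\pi_BZ),
\end{multline*}
where $H_1$ is ample on $\bA/B$.
\end{proof}

\section{Equations of non-degenerate subvarieties}

\subsection{Hilbert functions}

Let $A$ be a $g$-dimensional abelian variety over an algebraically closed field, and let $M$ be very ample and projectively normal. For a closed subscheme $Y$, let $\rk(Y,M)$ be the rank of $H^0(A,M)\to H^0(Y,M)$. If $Y$ is reduced of pure dimension $e$, then Chardin's bound \cite{Ch} says that
\begin{equation}\label{upper}
\rk(Y,M^n)\le\binom{n+e}{e}\deg_MY .
\end{equation}
The next lemma adapts the lower bound of Chardin and Philippon \cite{CP}.

\begin{Lemma}\label{lower}
Let $V(J)$ be the zero scheme of a subspace $J\subset H^0(A,M)$. Let $Y\subset V(J)$ be a closed subscheme of pure dimension $e$ whose irreducible components are components of $V(J)$. Then, for $n>g$,
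\[
\rk(Y,M^n)\ge\binom{n-g-1+e}{e}\deg_MY .
\]
\end{Lemma}

\begin{proof}
We may discard the embedded points of $Y$. Suppose first that $e=0$. The points of $Y$ are isolated zeros of $g$ general elements of $J$. Let $\mathcal K$ be their Koszul complex, twisted by $M^n$. Its terms are sums of ample line bundles, so they have no higher cohomology. Hence $H^0(A,M^n)\to\mathbb H^0(\mathcal K)$ is surjective.

The support of $\mathcal K$ is the disjoint union of $|Y|$ and a closed set, so $\mathcal K$ splits accordingly in the derived category. The first summand is the structure sheaf of a finite scheme containing $Y$. Thus $\rk(Y,M^n)=\deg Y$.

If $e>0$, cut $Y$ by a general section of $M$ and add that section to $J$. The resulting scheme $Y'$ satisfies the hypotheses and has the same degree. Moreover,
\[
\rk(Y,M^n)\ge\rk(Y,M^{n-1})+\rk(Y',M^n).
\]
The assertion follows by induction on $e$ and summation over $n$.
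\end{proof}

\subsection{Line bundles on an \'etale cover}

Return to $\bA$ and $L=\phi^*H$. Let $N$ be a sufficiently large unbounded power of $\ell^2$. After an infinitesimal change, we may assume that $\phi=\psi/N$ with $\psi\in p\sqrt N\End(\bA)$ internal. For fixed $\lambda\in\mathbb Z_{>0}$ and $c\in\ell^{\mathbb Z}$, consider the internal line bundle
\[
M_{\lambda,c}:=(\psi^*H)^{\lambda}\otimes H^{cN^2}.
\]
Its class is $[N]^*(\lambda L+cH)$ and is divisible by $N$. So it is very ample, projectively normal, and invariant under $\bA[N]$. For a closed subset $Z$, let $\tilde Z$ be the internal scheme $[N]^{-1}Z$, with its reduced structure over $\Kb$. Then
\begin{equation}\label{degree}
\deg_{M_{\lambda,c}}\tilde Z=N^{2g}\deg_{\lambda L+cH}Z .
\end{equation}
A \emph{$\bK$-variety} means an integral and geometrically reduced closed subscheme $W$ of the $\bK$-scheme $\bA$. In that case $\tilde W$ is defined over $K$.

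\begin{Lemma}\label{generic}
Let $W$ be a $\bK$-variety and $M$ a fixed power of $M_{\lambda,c}$.
\begin{enumerate}
\item If the zero set of an internal $K$-subspace of $H^0(\tilde W,M)$ is stable under $\bA[N]$, then its image under $[N]$ is a closed subset of the $\bK$-scheme $W$.
\item Suppose that $W$ is the locus of $y\in\bA(\Omega)$ over $\bK$. An internal section of $M$ on $\tilde W$ that is defined over $K$ and vanishes on $[N]^{-1}(y)$ is zero.
\end{enumerate}
\end{Lemma}

\begin{proof}
By B\'ezout's inequality over $K$, the degrees of the components of the zero set add up to at most $\deg_M\tilde W$. By (\ref{degree}), the image has bounded $H$-degree. This gives (1). For (2), apply (1) to the space of all such sections. The resulting closed set contains $y$, so it is $W$.
\end{proof}

\subsection{Non-degenerate subvarieties}

\begin{Definition}
An irreducible closed subset $W$ is \emph{non-degenerate} for $L$ if
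\[
\nu(B)+\dim\pi_BW>\dim W
\]
for every nonzero abelian subvariety $B$.
\end{Definition}

In that case $W$ has finite stabilizer, and $[n]W$ is non-degenerate for every fixed $n\ge1$. Part (1) below replaces the use of Ax's theorem in \cite{Ha}.

\begin{Proposition}\label{geom}
Let $W$ be a $\bK$-variety.
\begin{enumerate}
\item There is an abelian subvariety $B$ with $\nu(B)+\dim\pi_BW\le\nu(W)$.
\item If $W$ is non-degenerate, then there are bundles $M=M_{\lambda,c}$, with $c$ arbitrarily small, such that
\begin{equation}\label{star}
\rk(Y,M)\ge\tfrac32\rk(\tilde W,M)
\end{equation}
for every internal scheme $Y$ with $I_{\tilde W}^2\subset I_Y\subset I_{\tilde W}$ that has length at least two at each generic point.
\end{enumerate}
\end{Proposition}

\begin{proof}
We use induction on $g$. Let $\Sigma_{\lambda,c}$ be the image under $[N]$ of the zero set of $H^0(\bA,M_{\lambda,c}\otimes I_{\tilde W})$. By Lemma~\ref{generic}(1), it is a closed subset of the $\bK$-scheme $\bA$. It decreases when $\lambda$ or $c$ increases. By noetherianity it equals one set $\Sigma_c$ for all large $\lambda$.

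Choose an irreducible $Z\supset W$ of maximal dimension among those contained in some $\Sigma_c$. Then $Z$ is a component of $\Sigma_c$ for all small $c$. Fix a power $n>g$ of $\ell$ such that
\[
2\binom{n-g-1+e}{e}\ge\frac32\binom{n+e}{e}\qquad(0\le e\le g).
\]

\emph{Step 1.} Let $c$ be small, $\lambda$ large, and $M=M_{\lambda,c}$. Since $Z\subset\Sigma_{nc}$, we have $\rk(\tilde Z,M^n)=\rk(\tilde W,M^n)$. Lemma~\ref{lower}, (\ref{upper}) and (\ref{degree}) give
\[
\deg_{\lambda L+cH}Z\le\binom{n+g}{g}\deg_{\lambda L+cH}W .
\]
Letting $\lambda$ grow, we obtain $\nu(Z)\le\nu(W)$.

Next let $J$ be spanned by the $\ell$-th powers of the sections of $M$ that vanish on $\tilde W$. It kills every first-order thickening of $\tilde Z$. So Lemma~\ref{lower} and (\ref{upper}) prove (\ref{star}) for $Z$ and the bundle $M^{\ell n}$. Thus $Z$ has the property asserted in (2).

\emph{Step 2.} Suppose that $Z$ is stable under a nonzero abelian subvariety $B_1$. By Lemma~\ref{quotient},
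\[
\nu(W)\ge\nu(Z)\ge\nu(B_1)+\nu_{L_1}(\pi_{B_1}W).
\]
Apply (1) on $\bA/B_1$, and then Lemma~\ref{quotient} again. We obtain (1) with $B\supset B_1$. In particular $W$ is degenerate, so there is nothing to prove in (2).

\emph{Step 3.} Suppose that $Z$ has finite stabilizer. We show that $\nu(Z)=\dim Z$. Step 1 will then give $Z=W$, which proves (2), and (1) with $B=0$.

We use higher Gauss maps, as in \cite{Ab}. Let $Z_1$ be a geometric component of $Z$. Send a smooth point $z\in Z_1$ to the ideal of $Z_1-z$ in $\OO_{\bA,0}/\mathfrak m^i$. This defines a map to a Grassmannian. Two points with the same image for all $i$ differ by an element of the stabilizer. By noetherianity, the map is therefore quasi-finite for some fixed $i$.

The Pl\"ucker class $G$ is then big on the closure of the graph. So there is a fixed $a$ such that $H\cdot\Gamma\le a\,G\cdot\Gamma$ for all internal curves $\Gamma$ that meet a certain dense open set. Choose $i$ and $a$ that work for every component, and put $b=\dim\OO_{\bA,0}/\mathfrak m^i$.

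Take $M=M_{\lambda,c}$ satisfying (\ref{star}) for $Z$, with $abc\le1/2$. By (\ref{star}), the sections of $M\otimes I_{\tilde Z}$ generate it at the generic point of some component of $\tilde Z$. We may suppose that this component lies over $Z_1$.

Let $\tilde\Gamma$ be the normalization of a curve in this component that meets a suitable dense open set. On $\tilde\Gamma$, the universal subbundle is generically a quotient of a sum of copies of the jet bundle of $M^{-1}$. That jet bundle is an iterated extension of copies of $M^{-1}$, because $\Omega^1_\bA$ is trivial. Hence $\deg G\le b\deg M$ on $\tilde\Gamma$.

It follows that $H\cdot\Gamma\le2ab\lambda\,L\cdot\Gamma$ for general curves $\Gamma\subset Z_1$. Apply this to general complete intersections of ample classes tending to $L$ and $H$. We get
\[
L^jH^{\dim Z-j}\cdot Z_1\le2ab\lambda\,L^{j+1}H^{\dim Z-j-1}\cdot Z_1\qquad(j<\dim Z).
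\]
Therefore $\nu(Z)=\dim Z$.
\end{proof}

\section{Equations of small height}

In this section $\bA$ is a twisted product. The letter $C$ denotes fixed constants that \emph{depend only on $(\bA,H)$}. In particular, they do not depend on $\lambda$, $c$, $y$ or $W$.

\subsection{Small sections}

Fix $v_0\in S$. For $M=M_{\lambda,c}$ and an integer $t$, let $U_t$ be the $k$-space of sections $f\in H^0(\bA,M)$ over $K$ such that $\|f\|_{v_0}\le e^t$ and $\|f\|_v\le1$ for $v\ne v_0$.

\begin{Lemma}\label{basis}
For some $t_0\le Cq$, the space $U_{t_0}$ spans $H^0(\bA,M)$ over $K$.
\end{Lemma}

\begin{proof}
Write $\lambda$ and $cN^2$ as sums of four squares. Then $M=\bigotimes_{i=1}^8\psi_i^*H$ for internal endomorphisms $\psi_i$. By (P3), the section $f_0=\prod_i\psi_i^*s$ is nonzero and satisfies $\sum_v\log\|f_0\|_v\le Cq$.

The class of $M$ is congruent to $cN^2H$ modulo $p$. So the kernel of its polarization has order prime to $p$. Let $K_1$ be the field generated by this kernel, and $S_1$ its curve. By (P1), the cover $S_1\to S$ is tame and is unramified outside $D$. Hence $g_{S_1}\le C[K_1:K]$.

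The theta group acts irreducibly on the sections of $M$ \cite{Mu}. So the translates $f$ of $f_0$ span $H^0(\bA,M)\otimes K_1$. A lift of translation by a torsion point $a$ multiplies the canonical metrics by constants, whose logarithms add up to $\pm\hh_M(a)=0$. Thus $\sum_w\log\|f\|_w\le Cq$ for each translate $f$.

Consider the $b\in K_1$ for which $bf$ satisfies the inequalities defining $U_{t_0}$. They are the sections of a line bundle on $S_1$ of degree at least $[K_1:K](t_0-Cq-|D|)$. For a suitable $t_0=O(q)$, they span $K_1$ over $K$ by Riemann--Roch. The traces $\Tr_{K_1/K}(bf)$ lie in $U_{t_0}$ and span $H^0(\bA,M)$.
\end{proof}

\subsection{Local parametrizations}

At a place $w$, the kernel of reduction of the semi-abelian model is an open unit polydisc. We call its translates \emph{residue balls}. For a point $a$ of this kernel, let $|a|_w$ be the maximum norm of its coordinates. Put $|a|_w=1$ for all other points.

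Multiplication by $N$ is an isometric isomorphism between residue balls. Since $[p]$ factors through Frobenius,
\begin{equation}\label{contract}
|pa|_w\le|a|_w^p .
\end{equation}
On a residue ball, a canonically metrized line bundle is trivial with constant metric. At bad places this follows from the Raynaud uniformization (cf.\ \cite[\S4]{Gu2}).

\begin{Proposition}\label{chart}
Let $y$ be $L$-small. Suppose that its locus $W$ over $\bK$ is a non-degenerate $\bK$-variety of dimension $e$. Then there are $\delta_w\in(0,1]$ with $\sum_w\log\delta_w^{-1}\le Cq$ such that the following hold.
\begin{enumerate}
\item The residue ball of $y$ at $w$ has isometric coordinates $(z',z'')$ centred at $y$, with $e$ coordinates in $z'$, in which
\[
W\cap\{|z'|<\delta_w^2,\ |z''|<\delta_w\}
\]
is the graph of an analytic map on $\{|z'|<\delta_w^2\}$.
\item The vectors $\xi$ with $\sum_w\log\|\xi\|_w\le Cq$ are Zariski dense in $T_yW$.
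\end{enumerate}
\end{Proposition}

\begin{proof}
Choose $M$ by Proposition~\ref{geom}(2), with $c\,\hh_H(y)\le q/2$. For every $\tilde y\in[N]^{-1}(y)$ we have
\begin{equation}\label{heightM}
\hh_M(\tilde y)=\lambda\hh_L(y)+c\,\hh_H(y)\le q .
\end{equation}
The sections of $M$ of norm at most one form a vector bundle on $S$. Let $\mathcal Q$ be its image in $H^0(\tilde W,M)$, a vector bundle of rank $\rk(\tilde W,M)$.

By (\ref{heightM}), a global section of $\mathcal Q(-(q+1)v_0)$ vanishes at every $\tilde y$. It is therefore zero by Lemma~\ref{generic}(2). Thus the restriction of $U_t$ to $\tilde W$ has $k$-dimension at most
\[
(t+q+1)\rk(\tilde W,M).
\]
By Lemma~\ref{basis} and Riemann--Roch, the restriction of $U_t$ to any $K$-subscheme $Y$ has dimension at least
\[
(t-t_0-g_S)\rk(Y,M).
\]

Take $t=3(t_0+g_S+q+1)$. Let $J\subset U_t$ consist of the sections vanishing on $\tilde W$, and let $Y$ be defined by $I_{\tilde W}^2$ and $J$. The restrictions of $U_t$ to $Y$ and to $\tilde W$ have the same dimension. By the two estimates, $Y$ cannot satisfy (\ref{star}). So it has length one at some generic point.

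Hence there are $f_1,\dots,f_n\in J$, with $n=g-e$, such that $df_1\wedge\dots\wedge df_n$ is a nonzero section of $M^n\otimes\Omega^n_\bA$ on $\tilde W$. By Lemma~\ref{generic}(2), it is nonzero at some $\tilde y\in[N]^{-1}(y)$.

On the residue ball of $\tilde y$, the $f_i$ are power series with integral coefficients, after rescaling by $e^{-t}$ above $v_0$. Let $\Delta$ be the largest $n\times n$ minor of their Jacobian matrix at $\tilde y$, and put $\delta_w=|\Delta|_w$. The product formula, (P2) and (\ref{heightM}) give
\[
\sum_w\log\delta_w^{-1}\le n(t+q)+Cq .
\]
Let $z''$ be the variables of this minor. Substitute $z'=\Delta^2u'$ and $z''=\Delta u''$, and multiply $(f_i)$ by $\Delta^{-2}$ times the adjugate matrix. The implicit function theorem over the valuation ring then applies. It shows that the zero set of the $f_i$ in the stated polydisc is a graph. This graph agrees with $\tilde W$ near $\tilde y$, so it lies in $\tilde W$. Applying $[N]$ gives (1).

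In the basis of (P2), each covector $df_i(\tilde y)$ has height at most $t+Cq$. By Cramer's rule, their common kernel is spanned by vectors whose entries are minors. The $k$-linear combinations of these vectors give (2).
\end{proof}

\subsection{Multiplication by powers of $p$}

\begin{Theorem}\label{key}
Let $y$ be $L$-small, and suppose that its locus $W$ over $\Omega_0$ is non-degenerate.
\begin{enumerate}
\item We have $\hh_H(W-y)=o(q)$.
\item Suppose that $\dim W=0$. Then, for some fixed $n\ge1$, the point $z=ny$ generates a separable extension $K_1/K$ whose different has degree $o(q)$. Moreover, $z$ extends to a morphism from the curve $S_1$ of $K_1$ to the N\'eron model of $\bA$ over $S$.
\end{enumerate}
\end{Theorem}

\begin{proof}
The variety $W$ is defined over a finite extension of $\bK$, and $[p^i]$ factors through the $i$-th relative Frobenius. So the locus of $p^iy$ over $\bK$ is geometrically reduced for all large fixed $i$. Proposition~\ref{chart} applies to all these points \emph{with the same constant}.

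(1) We may assume that $\dim W>0$. Put $V=W-y$ and $V_i=[p^i]V$, so that $\hh_H(V_i)=p^{2i}\hh_H(V)$. By the Hilbert--Samuel formula on models (cf.\ \cite[\S4]{Gu1}), there are an internal integer $a>0$ and a nonzero $\theta\in H^0(V_i,H^a)$ such that
\[
\sum_w\log\|\theta\|_w\le-a\bigl(p^{2i}\hh_H(V)-1\bigr).
\]
Let $\mu$ be the order of $\theta$ at the smooth point $0$. Its pullback to $V$ is a nonzero section of $H^{ap^{2i}}$ of order at least $p^i\mu$. Hence
\[
\mu\le ap^i\deg_HV .
\]
Let $\Phi$ be the leading form of $\theta$. Choose $\xi$ as in Proposition~\ref{chart}(2) with $\Phi(\xi)\ne0$. Cauchy's estimate on the graph in Proposition~\ref{chart}(1) gives
\[
|\Phi(\xi)|_w\le\|\theta\|_w\,\delta_w^{-2\mu}\,\|\xi\|_w^\mu .
\]
By the product formula,
\[
p^{2i}\hh_H(V)-1\le Cq\,p^i\deg_HV .
\]
Since $i$ is arbitrarily large, (1) follows.

(2) Choose $z$ of least degree among the fixed positive multiples of $y$. Then $K_1=K(z)$ is separable, and every fixed positive multiple of $z$ generates it. For semi-abelian reduction, the ramification index kills the cokernel of the base change map on component groups. So, after multiplying $z$ by $[K_1:K]!$, we obtain the last assertion.

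Let $z^\sigma\ne z$ be a conjugate. Then $p^iz^\sigma\ne p^iz$. Proposition~\ref{chart}(1) for $p^iz$, together with (\ref{contract}), gives
\[
p^i\sum_w\log|z^\sigma-z|_w^{-1}\le Cq .
\]
So the sum is $o(q)$.

Let $\varpi$ be a uniformizer of $K_{1,w}$, which is totally ramified over $K_v$. The local different is generated by $\prod_{\sigma\ne1}(\sigma\varpi-\varpi)$, where $\sigma$ runs over the $K_v$-embeddings. Since $z$ is integral, $|z^\sigma-z|_w\le|\sigma\varpi-\varpi|_w$. Summing over $w$ and over the boundedly many conjugates proves (2).
\end{proof}

\section{Points of small discriminant}

We recall the Mordell--Lang theorem in the form in which Hrushovski proves it.

\begin{Theorem}[{\cite[\S6]{Hr}; see also \cite{Bo}}]\label{hrushovski}
Let $\mathcal U$ be an $\aleph_1$-saturated separably closed field with $[\mathcal U:\mathcal U^p]=p$, and let $A$ be an abelian variety over $\mathcal U$. Let $Y\subset A$ be an irreducible subvariety with finite stabilizer. Suppose that a coset of $\bigcap_ip^iA(\mathcal U)$ in $A(\mathcal U)$ meets $Y$ in a dense set. Then the abelian subvariety generated by $Y-Y$ is isogenous to one defined over $\bigcap_i\mathcal U^{p^i}$.
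\end{Theorem}

The next proof uses jets in the manner of Buium and Voloch \cite{BV}.

\begin{Proposition}\label{disc}
Let $A$ be a fixed abelian variety over $K$ with N\'eron model $\mathcal A$, and suppose that $q$ is unbounded. Let $K_1/K$ be an internal separable extension of bounded degree whose different $\mathfrak d$ has degree $o(q)$, and let $z\in\mathcal A(S_1)$. If the locus $Y$ of $z$ over $\kappa$ has finite stabilizer, then $Y-Y$ lies in the image of the $\Kb/k$-trace of $A$.
\end{Proposition}

\begin{proof}
Let $\mathcal U$ be the ultrapower of $K^{\mathrm{sep}}$, and put $\kappa_1=\kappa\cap\Omega_0\cap\mathcal U$. This field is separably closed and contains $K$. Fix a separating element $t\in K$. Differentiating minimal polynomials shows that $\kappa_1$ is stable under $d/dt$. Hence $t$ is a $p$-basis of both $\kappa_1$ and $\mathcal U$. By Ershov's theorem (see \cite{Bo}), $\kappa_1$ is an elementary subfield of $\mathcal U$.

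\emph{Step 1: $Y$ is defined over $\kappa_1$.} Let $G$ be a form over $\kappa$ that vanishes at $z$, with coefficients $G_1,\dots,G_n$. Consider the $K_1$-linear map
\[
K_1^n\to\Kb,\qquad (a_i)\mapsto\sum_ia_iG_i .
\]
Let $\Lambda$ be its kernel, and let $\mathcal E$ be the vector bundle on $S_1$ that is the image of $\OO_{S_1}^n$. By the product formula, $H^0(\mathcal E(-E))=0$ for every divisor $E$ of degree greater than $[K_1:K]h(G)$. Since $g_{S_1}=o(q)$, Riemann--Roch gives $\deg\mathcal E=o(q)$.

Thus $\Lambda$ has height $o(q)$, and it is cut out by linear forms over $\kappa_1$. The vector of monomials of $z$ lies in $\Lambda$. So these linear forms give polynomials over $\kappa_1$ that vanish at $z$, and their span contains $G$.

\emph{Step 2: jets.} Let $\partial=\sum_j\partial^{[j]}\eta^j$ be the Hasse derivation of $K^{\mathrm{sep}}$ with $\partial t=t+\eta$. Fix $i$, and put $n=\deg[p^i]$. Let $J_n$ be the $n$-th jet group of $A$ with respect to $\partial$, and let $\nabla:A(K^{\mathrm{sep}})\to J_n(K^{\mathrm{sep}})$ be the natural homomorphism. The algebraic group $J_n/p^iJ_n$ is killed by $p^i$, so it is affine. Let $\mu$ be the composite of $\nabla$ with the projection to this group.

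We claim that $\ker\mu\subset p^iA(K^{\mathrm{sep}})$. If $\mu(a)=0$, then $\partial$ extends to a homomorphism from a local ring of the finite scheme $[p^i]^{-1}(a)$ to $\Kb[\eta]/\eta^{n+1}$. Suppose that the residue field of this ring is not $K^{\mathrm{sep}}$. It then contains $t^{1/p}$, so $(u^p-t)^n=0$ for some $u$ in the ring. The image of $u^p-t$ has $\eta$-coefficient $-1$, so its $n$-th power is nonzero. This contradiction proves the claim.

Next we show that $\mu(z)$ has coordinates in $\kappa_1$. Cover $\mathcal A$ by finitely many affine open sets. On each of them, the coordinates of $\mu$ are fixed polynomials over $K$ in the Hasse derivatives of the affine coordinates. At each place $w$ of $K_1$, the point $z$ is integral in one of these charts. For $a\in\OO_w$, the chain rule gives
\[
\ord_w\partial^{[j]}a\ge-2j\ord_w\mathfrak d-O(1),
\]
where the last term occurs only above a fixed finite subset of $S$. Hence $h(\mu(z))=O(\deg\mathfrak d+1)=o(q)$.

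\emph{Step 3.} The map $\mu$ is definable with parameters in $K$. Since $\kappa_1$ is an elementary subfield, the Zariski closure of
\[
\{a\in Y(\kappa_1)\mid\mu(a)=\mu(z)\}
\]
contains $z$. So this closure is $Y$. By Step 2, $Y\cap(z+p^iA(\mathcal U))$ is dense in $Y$ for every $i$. By saturation, so is $Y\cap(z+\bigcap_ip^iA(\mathcal U))$.

The algebraically closed field $\bigcap_i\mathcal U^{p^i}$ contains $k$ but not $t$. Theorem~\ref{hrushovski} and (D) now give the assertion.
\end{proof}

\section{Conclusions}

\subsection{Small points of twisted products}

With the standard part of $h/q$ as its height, $F$ is a non-archimedean globally valued field. Its subfield of elements of height zero is $\kappa$. We use the following theorem, which extends from countable to arbitrary fields as remarked in \cite{LLY}.

\begin{Theorem}[{Lin--Lu--Yap \cite[Theorem 1.4]{LLY}}]\label{LLY}
Let $V$ be a subvariety of canonical height zero of an abelian variety over $F$. Then $V$ is a translate of the sum of an abelian subvariety and the image of a $\kappa$-subvariety of the $F/\kappa$-trace.
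\end{Theorem}

Let $\bA$ be a twisted product and $y=(y_j)\in\bA(F)$. Let $Y_0$ be the locus of $y_0$ over the algebraic closure of $K_0\kappa$. For $j\ge1$, let $Y_j$ be the locus of $y_j$ over $\kappa$. Put $Y=\prod_jY_j$ and
\[
d(B):=\dim Y-\dim\pi_BY .
\]
Every abelian subvariety $B$ is a product by Lemma~\ref{product}(1), and each $y_j$ is generic in $Y_j$. So $d(B)$ is the local dimension of $Y\cap(y+B)$ at $y$, and $\pi_BY$ is the variety attached to $\pi_By$.

\begin{Theorem}\label{structure}
Let $y$ be $L$-small. Assume that, for $j\ge1$, the image of $y_j$ in a nonzero quotient of $\bA_j$ is never small. Then there is an abelian subvariety $B$ such that $\pi_By$ is small and $\nu(B)\le d(B)$.
\end{Theorem}

\begin{proof}
The assertion is unchanged by isogenies of the $A_j$. It is also unchanged when all data are conjugated by a power of Frobenius, which only rescales $q$. So we may apply it to quotients of $\bA$ by induction on the dimension.

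If some $B_1\ne0$ satisfies $\nu(B_1)\le d(B_1)$, we conclude by passing to $\bA/B_1$ and using Lemma~\ref{quotient}. We therefore assume that
\begin{equation}\label{minimal}
\nu(B)>d(B)\qquad\text{for all }B\neq0,
\end{equation}
and show that $y$ is small. By (\ref{minimal}), each $Y_j$ has finite stabilizer.

\emph{Step 1: adjoining parameters.} Let $\Gamma$ be a curve of genus two over $\mathbb F_p$, embedded in its jacobian $J$. Choose $u\in\Gamma(\kappa)^n$ such that $Y$ is defined over the algebraic closure of $\Omega_0(u)$. Regard $\bA^+=\bA\times J^n$ as a twisted product, by adding $J^n$ to $A_0''$. Let $L^+$ be the sum of $L$ and an ample class on $J^n$. Then $y^+=(y,u)$ is $L^+$-small.

We claim that its locus $W$ over $\Omega_0$ is non-degenerate. Let $B^+\ne0$ be an abelian subvariety of $\bA^+$. Let $B'$ be its image in $J^n$, and let $B$ be the reduced identity component of $B^+\cap\bA$. The product formula for intersection numbers used in Lemma~\ref{quotient} gives
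\[
\nu_{L^+}(B^+)\ge\nu(B)+\dim B'.
\]
Put $E=\Omega_0(\pi_{B^+}y^+)$. Then
\begin{align*}
\dim W-\dim\pi_{B^+}W&=\td(u/E)+\td(y/E(u))\\
&\le\dim\bigl(\Gamma^n\cap(u+B')\bigr)+d(B).
\end{align*}
Since $\Gamma^n$ contains no coset of positive dimension, the first term is less than $\dim B'$ if $B'\ne0$. The second is less than $\nu(B)$ if $B\neq0$. At least one of $B$ and $B'$ is nonzero, so the claim follows.

\emph{Step 2: reduction to a point of bounded degree.} By Theorem~\ref{key}(1), the variety $V=W-y^+$ satisfies $\hh_H(V)=o(q)$. Apply (P4) to the Chow forms of $V$ and of its multiples. We see that $V$ is defined over $F$ and has canonical height zero there.

It has finite stabilizer and contains $0$. So Theorem~\ref{LLY} and Lemma~\ref{product}(2) give $V\subset\bT\times J^n$. By (P4) again, $V$ is defined over $\kappa$.

For large $a$, the difference map
\[
(w_1,\dots,w_a)\mapsto(w_2-w_1,\dots,w_a-w_{a-1})
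\]
is generically finite on $W^a$ (cf.\ \cite[Lemma 3.1]{Zh}). It has the same image on $W^a$ and on $V^a$. This image is therefore defined over the algebraically closed field $\kappa\cap\Omega_0$.

Choose a point of the image over this field whose fibre is finite. The points of the fibre in $W^a$ are defined over $\Omega_0$, and those in $V^a$ are defined over $\kappa$. Projecting to $\bA$, we obtain
\[
z\in\bA(\Omega_0)\qquad\text{with}\qquad z-y\in\bT(\kappa).
\]
Replacing $y$ by $z$ translates $Y$, and preserves both the hypotheses and the desired conclusion. So we may assume that $y\in\bA(\Omega_0)$. By (\ref{minimal}), the subvariety $\{y\}$ is non-degenerate.

\emph{Step 3: we have $\tau=0$.} Suppose that $\tau\ge1$. Then $q$ is unbounded and $\bA_\tau=A_\tau$. By Theorem~\ref{key}(2), Proposition~\ref{disc} applies to a multiple of $y_\tau$. Hence $Y_\tau$ projects to a single point of $A'_\tau$. This point is defined over $\kappa$, so it is small. Since $A'_\tau\ne0$, this contradicts the hypothesis on $y_\tau$.

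\emph{Step 4.} Now $q=1$ and $\bA=A_0'\times\bT$, where $\bT$ is internally defined over $k$. There is no nonzero internal homomorphism between the two factors. So $\phi$ and $L$ decompose accordingly. Write $y=(y',y'')$.

If $y''$ were not a $k$-point, it would trace out a curve in $\bT$ of bounded $H$-degree and infinitesimal $L$-degree. Proposition~\ref{geom}(1) would then give a $B\ne0$ with $\nu(B)=0$, contrary to (\ref{minimal}). So $y''$ is small.

Canonical heights of points of bounded degree on $A_0'$ are rational numbers with bounded denominators. Indeed, a bounded multiple of such a point lies in the identity component of the N\'eron model, where the height is computed by the degree of a line bundle. Since $y'$ also has bounded height, $\psi\mapsto\hh_H(\psi y')$ is a fixed rational quadratic form on $\End(A_0')\otimes\mathbb Q$.

Its kernel is a left ideal, generated by some endomorphism $\psi_0$. Since $y$ is $L$-small, the standard part of $\phi|_{A'_0}$ lies in the real span of this ideal. Thus $\nu$ vanishes on the identity component of $\ker\psi_0$. By (\ref{minimal}), $\psi_0$ is an isogeny. Hence $\hh_H(y')=0$, and the theorem holds with $B=0$.
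\end{proof}

\subsection{The main result}\label{proofmain}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that the set in the theorem is dense for every $\epsilon>0$. We shall find an abelian subvariety $B$ such that $\pi_BX$ has dense small points and
\begin{equation}\label{goal}
r\le\dim X-\dim\pi_BX+\dim A/B .
\end{equation}
Then $X+B$ has dense small points, being isogenous to $B\times\pi_BX$. It is special by Theorem~\ref{XY}. So (\ref{goal}) gives $r\le\dim X+s(X)$, a contradiction.

Passing to the generic complete intersection curve of the base embeds $K$ in a function field of one variable over a larger algebraically closed field. It multiplies all heights on $\Kb$ by one positive constant (cf.\ \cite[\S3]{Gu1}). It changes neither the abelian subvarieties nor the density of a set of $\Kb$-points. We work over this field, still called $K$, and take all points from the original sets.

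Let $I$ be the directed set of pairs consisting of a proper closed subset of $X$ and a positive integer. Choose an ultrafilter containing its tails. We obtain a point $x\in X(\Omega)$, generic over $\Kb$, with $\hh(x^{\mathrm f})\le R$. Moreover $x=b+z$, where $\hh(z)=o(1)$ and $b$ lies in an internal abelian subvariety $G$ of codimension at least $r$.

We separate the scales as in \cite{OAI}. If $\hh(x)$ is unbounded, choose a power $s$ of $p$ comparable to it. Let $Q$ be a quotient of $A$ of maximal dimension in which $x$ has height $o(s)$, and choose an isogeny $A\to Q\times Q'$ extending the projection. By maximality, the height of $x$ in each nonzero quotient of $Q'$ is comparable to $s$. Now repeat the construction on $Q$.

After an isogeny, we have $A=\prod_{j=0}^mA_j$ and $\hh(x_j)=O(s_j)$, with $s_0=1$ and $s_j=o(s_{j+1})$. For $j\ge1$, the height of $x_j$ in each nonzero quotient of $A_j$ is comparable to $s_j$. The bound on $\hh(x^{\mathrm f})$ forces $A_j^{\mathrm f}=0$ for $j\geq1$.

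Form the twisted product $\bA$ of \S\ref{twisted}, and put $y=(x_j^{(q_j)})_j\in\bA(F)$. On each factor, the map $A\to\bA$ is an internal Frobenius isogeny or the inverse of one. It carries $G$ to an internal abelian subvariety of the same dimension. It carries $z$ to a small point, because $q_j\le q$.

Let $\phi$ be the symmetric idempotent whose kernel is the image of $G$, and put $L=\phi^*H\le H$. Then $y$ is $L$-small and $\nu(\bA)\ge r$. Theorem~\ref{structure} gives an abelian subvariety $\mathbf B$ such that $\pi_{\mathbf B}y$ is small and $\nu(\mathbf B)\le d(\mathbf B)$.

By Lemma~\ref{product}(1) and the choice of the scales, $\mathbf B$ is the twist of $B=B_0\times A_1\times\dots\times A_m$ for some $B_0\subset A_0$. The generic point $\pi_Bx$ of $\pi_BX$ has infinitesimal height, so $\pi_BX$ has dense small points.

For $j\ge1$, the automorphism $a\mapsto a^{q_j}$ carries $\Kb(x_0,\dots,x_{j-1})$ into $\kappa$. For $j=0$ it carries $\Kb$ onto $K_0$. Therefore
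\begin{align*}
d(\mathbf B)&\le\td\bigl(x_0/\Kb(\pi_Bx)\bigr)+\sum_{j\ge1}\td\bigl(x_j/\Kb(x_0,\dots,x_{j-1})\bigr)\\
&=\dim X-\dim\pi_BX .
\end{align*}
Finally, Lemma~\ref{quotient} gives $r\le\nu(\bA)\le\nu(\mathbf B)+\dim A/B$. This proves (\ref{goal}).
\end{proof}

\subsection{Further results}

\begin{proof}[Proof of Corollary~\ref{cor}]
If the trace is trivial, then $A^{\mathrm f}=0$ and the special subvarieties are the torsion cosets. So (1) is the case $s(X)=0$ of Theorem~\ref{main}.

For (2) we use Pink's reduction \cite{Pink}. Choose $\gamma=(\gamma_1,\dots,\gamma_n)$ whose entries span $\Gamma\otimes\mathbb Q$. After passing to a multiple, $\gamma$ generates a dense subgroup of an abelian subvariety $A'\subset A^n$. Since $X-X$ generates $A$, the variety $X\times\{\gamma\}$ lies in no proper torsion coset of $A\times A'$.

Suppose that $x=b+\gamma'+z$, where $b\in B$, $\codim B>d$, $\gamma'\in\Gamma$ and $z\in A(\epsilon)$. There are an integer $a\ge1$ and a homomorphism $\psi:A'\to A$ with $a\gamma'=\psi(\gamma)$. Then $(x-z,\gamma)$ lies in the subgroup
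\[
\{(u,v)\in A\times A'\mid au-\psi(v)\in B\},
\]
which has codimension greater than $d$. Its components are torsion cosets. Thus
\[
(x,\gamma)\in(A\times A')^{[d+1]}+(A\times A')(\epsilon),
\]
and (1) applies to $X\times\{\gamma\}$.
\end{proof}

\end{document}
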